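\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Unconditional sequences and decompositions in UMD-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in a UMD-space: (a) every normalized weakly null sequence
has an unconditional subsequence; (b) every separable subspace embeds
into a reflexive space with an unconditional basis, and also into a
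UMD-space with a basis and an unconditional finite-dimensional
decomposition. In particular, the unconditional basic sequence problem
has a positive answer for UMD-spaces, and (a), (b) hold in all
noncommutative $L_p$ spaces, $1<p<\infty$. The proofs rest on the
delta-convexity of the duality form on $X\oplus X^*$. A variant of the
construction embeds every separable superreflexive space into a
superreflexive space with a basis.
\end{abstract}

\maketitle

\section*{Introduction}

A real or complex Banach space $X$ is a {\em UMD-space} if the differences
of $X$-valued martingales are unconditional in $L_p(X)$ for some
(equivalently, every) $p\in(1,\infty)$. This is a condition on $X$-valued
functions. We ask how much unconditional structure it forces on $X$ itself,
and we consider two properties.

\begin{enumerate}
\item[(WU)] {\em Every normalized weakly null sequence in $X$ has an
unconditional subsequence.}
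\item[(EU)] {\em $X$ embeds isomorphically into a space with an
unconditional basis.}
\end{enumerate}
By a gliding hump argument, (EU) implies (WU). Maurey and Rosenthal
\cite{MR} found spaces without (WU), and Gowers and Maurey \cite{GM} found
an infinite-dimensional space with no unconditional basic sequence.
Ferenczi \cite{Fe} showed that such a space can be uniformly convex. For
general UMD-spaces, as far as we know, even the existence of one
unconditional basic sequence has been open. A concrete case is that of the
noncommutative spaces $L_p(\mathcal M)$ with $1<p<2$ and $\mathcal M$ not
hyperfinite, for which (WU) was left open by Haagerup, Rosenthal and
Sukochev \cite{HRS}. We prove that {\em every UMD-space has} (WU), and that
{\em every separable UMD-space has} (EU).

Section~\ref{S:control} starts from an idea of Kalton, Konyagin and
Vesel\'y \cite{KKV}. By taking an infimum over Walsh-Paley martingales,
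they showed that the quadratic form $x^*(x)$ on $X\oplus X^*$ is a
difference of continuous convex functions when $X$ is a UMD-space. A
continuous convex function cannot decrease along the kernel of a
subgradient. Hence, once the convex functions are available, martingale
differences can be replaced by vectors from suitable subspaces of finite
codimension.

In Section~\ref{S:seq} we deduce (WU), with an unconditional constant
arbitrarily close to the UMD constant (Theorem~\ref{T:WU}).

Section~\ref{S:fdd} contains the main result, Theorem~\ref{T:main}. It
gives (EU), and it also gives a superspace which is again a UMD-space and
has a basis and an unconditional finite-dimensional decomposition. If $X$
has the approximation property, it is complemented in such a space. The
closest earlier embedding theorems are those of Zippin \cite{Zi}, Johnson
and Zheng \cite{JZ}, and Schlumprecht \cite{Sch}. They preserve
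reflexivity, but give no local information on the superspace. Our
construction also settles the question whether a separable superreflexive
space embeds into a superreflexive space with a basis
(Theorem~\ref{T:super}); the universal space of Odell and Schlumprecht
\cite{OS} is only reflexive.

In Section~\ref{S:further} we obtain a converse to a theorem of Aldous,
apply the results to noncommutative $L_p$ spaces and to operators on
UMD-spaces, and pose two problems.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{A control function for the duality form}\label{S:control}

Throughout, $1<p<\infty$ and $p'=p/(p-1)$. ``Signs'' are the numbers
$\pm1$, and convexity refers to real scalars. Let $r_1,r_2,\dots$ be
independent symmetric random signs. A {\em Walsh-Paley martingale} is a
finite sequence $(f_0,\dots,f_n)$ in which $f_0$ is a constant vector and
\[
df_k:=f_k-f_{k-1}=r_k\,v_k(r_1,\dots,r_{k-1})\qquad(1\le k\le n)
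\]
for some vector-valued functions $v_k$. Random signs $\theta_k$ are
{\em predictable} if each $\theta_k$ is a function of $r_1,\dots,r_{k-1}$.

The {\em UMD constant} $\beta_p(X)$ is the least $\beta$ such that
$\|\sum\theta_kd_k\|_p\le\beta\|\sum d_k\|_p$ for all finite martingale
difference sequences $(d_k)$ in $L_p(X)$ and all signs $\theta_k$. We use
the following standard facts (see \cite{B2} and \cite[Chapter~4]{HNVW}).

\begin{fact}\label{F:UMD}
Let $X$ be a UMD-space.
\begin{enumerate}
\item[(a)] For every $X$-valued Walsh-Paley martingale and all predictable
signs, $\|\sum_{k=1}^n\theta_k\,df_k\|_p\le\beta_p(X)\|f_n\|_p$.
\item[(b)] $X$ is superreflexive, and $\beta_{p'}(X^*)=\beta_p(X)$.
\item[(c)] $\beta_p(Y)\le\beta_p(X)$ if $Y$ is a quotient of a subspace of
$L_p(\mu;X)$. Hilbert spaces, and finite direct sums of UMD-spaces, are
UMD-spaces.
\end{enumerate}
\end{fact}

In the rest of this section $X$ is a UMD-space and $\beta=\beta_p(X)$. On
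$X\oplus X^*$ put
\[
Q(x,x^*)=\operatorname{Re}x^*(x),\qquad
\rho(x,x^*)=\frac{\beta^p\|x\|^p}{p}+\frac{\|x^*\|^{p'}}{p'}.
\]
A {\em control function} for $Q$ is a continuous function $\psi$ such that
$\psi+Q$ and $\psi-Q$ are convex. The next lemma and its proof come from
\cite[Section~2]{KKV}. We repeat the argument because we need the constant.

\begin{lemma}\label{L:psi}
$Q$ has an even control function $\psi$ with $0\le\psi\le\rho$.
\end{lemma}

\begin{proof}
Let $F_k=(f_k,g_k)$, $0\le k\le n$, be a Walsh-Paley martingale in
$X\oplus X^*$. Since $Q$ is even, $Q(dF_k)$ does not depend on $r_k$. Thus
$|Q(dF_k)|=\theta_kQ(dF_k)$ for some predictable signs. By orthogonality of
martingale differences, Fact~\ref{F:UMD}(a) and Young's inequality,
\[
\E\sum_{k=1}^n|Q(dF_k)|
=\E\,Q\Bigl(\sum_{k=1}^n\theta_k\,df_k,\ g_n\Bigr)
\le\beta\|f_n\|_p\|g_n\|_{p'}\le\E\rho(F_n).
\]
For $w\in X\oplus X^*$ define
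\[
\psi(w)=\inf\Bigl\{\E\rho(F_n)-\E\sum_{k=1}^n|Q(dF_k)|\Bigr\},
\]
the infimum being over Walsh-Paley martingales of all lengths with $F_0=w$.
Then $\psi$ is even and $0\le\psi\le\rho$.

Take two martingales starting at $w+v$ and $w-v$. After adding zero
differences they have the same length. Form the martingale which moves from
$w$ to $w+r_1v$ and then follows the appropriate one of the two, using
$r_2,r_3,\dots$. Passing to infima, we get
\[
\psi(w)\le\tfrac12\psi(w+v)+\tfrac12\psi(w-v)-|Q(v)|.
\]
Since $\frac12Q(w+v)+\frac12Q(w-v)-Q(w)=Q(v)$, both functions $\psi\pm Q$
are midpoint convex. They are locally bounded, hence convex and continuous.
\end{proof}

We now eliminate the dual variable by setting
\[
U(x,y)=p\,\inf_{x^*\in X^*}\bigl[\psi(x,x^*)-Q(y,x^*)\bigr],
\qquad x,y\in X.
\]
The result is a function of the kind introduced by Burkholder
\cite{B1,B2}.

\begin{lemma}\label{L:U}
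The function $U$ is finite and Lipschitz on bounded sets. Moreover, for all
$x,y\in X$ and each sign $\theta$:
\begin{enumerate}
\item[(a)] $U(x,y)\le\beta^p\|x\|^p-\|y\|^p$;
\item[(b)] the function $h\mapsto U(x+h,y+\theta h)$ is convex on $X$;
\item[(c)] $U(x,\theta x)\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
At first we allow the value $-\infty$. Part (a) follows from $\psi\le\rho$,
because $\sup_{x^*}[Q(y,x^*)-\|x^*\|^{p'}/p']=\|y\|^p/p$. For (b), write
\[
\psi(x+h,x^*)-Q(y+\theta h,x^*)
=(\psi-\theta Q)(x+h,x^*)-Q(y-\theta x,x^*).
\]
The right-hand side is jointly convex in $(h,x^*)$, so its infimum over
$x^*$ is convex in $h$. Next, $U$ is even and $U(0,0)=0$, so (b) gives (c).

The function $V(a,b)=U(a+b,a-b)$ is separately convex by (b), and bounded
above on bounded sets by (a). By (c),
\[
0\le 2V(a,0)\le V(a,b)+V(a,-b),
\]
so $V$ is also bounded below on bounded sets. A convex function with
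absolute value at most $M$ on a ball of radius $2R$ is $(2M/R)$-Lipschitz
on the concentric ball of radius $R$. Applying this in each variable, we
see that $V$, and hence $U$, is Lipschitz on bounded sets.
\end{proof}

The following lemma is the step from martingales to the linear structure
of $X$.

\begin{lemma}\label{L:codim}
Let $\mathcal K\subset X\times X$ be compact, and let $R,\delta>0$. There
is a closed subspace $X'\subset X$ of finite codimension such that
\[
U(x+h,y\pm h)\ge U(x,y)-\delta
\qquad\text{whenever $(x,y)\in\mathcal K$, $h\in X'$, $\|h\|\le R$.}
\]
\end{lemma}

\begin{proof}
Let $L>0$ be a Lipschitz constant of $U$ on a ball containing all points
$(x+h,y\pm h)$ with $(x,y)\in\mathcal K$ and $\|h\|\le R$. Take a finite
$(\delta/2L)$-net $\{(x_i,y_i)\}$ in $\mathcal K$. By Lemma~\ref{L:U}, each
function $h\mapsto U(x_i+h,y_i+\theta h)$ is convex and continuous. So it
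has a subgradient at $0$: there is $x^*_{i,\theta}\in X^*$ with
\[
U(x_i+h,y_i+\theta h)\ge U(x_i,y_i)+\operatorname{Re}x^*_{i,\theta}(h)
\qquad(h\in X).
\]
Let $X'$ be the intersection of the kernels of these finitely many
functionals. At the points of the net the required inequality holds
without $\delta$. Passing to an arbitrary point of $\mathcal K$ changes
each side by at most $\delta/2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Unconditional sequences}\label{S:seq}

A sequence $(x_k)$ is {\em $B$-unconditional} if
$\|\sum\theta_k\alpha_kx_k\|\le B\|\sum\alpha_kx_k\|$ for all finitely
supported scalar sequences $(\alpha_k)$ and all signs $\theta_k$. Since our
spaces need not have bases, we use the following substitute for block
sequences.

\begin{definition}
A {\em ladder} in a separable Banach space $X$ consists of
finite-dimensional subspaces $\{0\}=E_0\subset E_1\subset\cdots$ with dense
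union, and closed subspaces $X=X_0\supset X_1\supset\cdots$ of finite
codimension, such that
\begin{equation}\label{E:ladder}
\|e\|\le2\|e+h\|\qquad(e\in E_n,\ h\in X_n).
\end{equation}
A sequence $(u_k)_{k\ge1}$, finite or infinite, is {\em skipped} if there
are integers $0\le m_0<m_1<\cdots$ such that
$u_k\in X_{m_{k-1}}\cap E_{m_k}$ for each $k$.
\end{definition}

\begin{observation}\label{O:ladder}
(a) Ladders are built in the order $E_1,X_1,E_2,X_2,\dots$. One puts the
$n$-th term of a dense sequence into $E_n$. One obtains \eqref{E:ladder} by
taking $X_n$ inside the kernels of finitely many norm-one functionals which
$2$-norm $E_n$. At each step we are free to enlarge $E_n$ and to shrink
$X_n$. The conditions (L1)--(L3) below ask for nothing else, so they can be
imposed simultaneously.

(b) By \eqref{E:ladder} and density, $\bigcap_nX_n=\{0\}$. Hence, if $X$ is
reflexive, every bounded sequence $h_n\in X_n$ is weakly null.

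(c) If $(u_k)_{k\le N}$ is skipped and $s_k=u_1+\dots+u_k$, then
$s_k\in E_{m_k}$ and $s_N-s_k\in X_{m_k}$. So $\|s_k\|\le2\|s_N\|$ and
$\|u_k\|\le4\|s_N\|$.
\end{observation}

Let $X$ be a separable UMD-space, let $B>\beta=\beta_p(X)$, and put
$\delta=B^p-\beta^p$. By Lemma~\ref{L:codim}, once $E_n$ is chosen
($n\ge1$), every sufficiently small $X_n$ has the following property.
\begin{enumerate}
\item[(L1)] {\em $U(x+h,y\pm h)\ge U(x,y)-2^{-n}\delta$ whenever
$x,y\in E_n$, $h\in X_n$, $\|x\|,\|y\|\le4n$ and $\|h\|\le4$.}
\end{enumerate}

\begin{proposition}\label{P:skipped}
If a ladder satisfies {\rm(L1)}, then all its skipped sequences are
$B$-unconditional.
\end{proposition}

\begin{proof}
Multiplying the terms of a skipped sequence by scalars gives a skipped
sequence. So let $(u_k)_{k\le N}$ be skipped, let $\theta_k$ be signs, and
put $s_k=\sum_{i\le k}u_i$ and $t_k=\sum_{i\le k}\theta_iu_i$. We must show
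that $\|t_N\|\le B\|s_N\|$. By Observation~\ref{O:ladder}(c) we may assume
that $\|s_N\|=1$, and then
\[
\|s_k\|\le2,\qquad\|u_k\|\le4,\qquad\|t_k\|\le4k\le4m_k.
\]
For $1\le k<N$ we have $s_k,t_k\in E_{m_k}$ and $u_{k+1}\in X_{m_k}$. Thus
(L1) gives
\[
U(s_{k+1},t_{k+1})\ge U(s_k,t_k)-2^{-m_k}\delta .
\]
Moreover, $U(s_1,t_1)\ge0$ by Lemma~\ref{L:U}(c). Summing, and using
Lemma~\ref{L:U}(a), we obtain
$-\delta\le U(s_N,t_N)\le\beta^p-\|t_N\|^p$. Hence $\|t_N\|\le B$.
\end{proof}

\begin{theorem}\label{T:WU}
Let $X$ be a UMD-space and $\eps>0$. Every normalized weakly null sequence
in $X$ has a $(\beta_p(X)+\eps)$-unconditional subsequence.
\end{theorem}

\begin{proof}
Replacing $X$ by the closed span of the sequence $(x_j)$, we may assume
that $X$ is separable. Choose $B>\beta_p(X)$ and $0<\eta<1/8$ with
$(B+8\eta)/(1-8\eta)\le\beta_p(X)+\eps$, and take a ladder satisfying (L1).

For each $m$ we have $\operatorname{dist}(x_j,X_m)\to0$, because $X/X_m$ is
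finite-dimensional. Also, $\bigcup_n(X_m\cap E_n)$ is dense in $X_m$,
because a dense subspace meets every closed subspace of finite codimension
densely. So we can choose inductively $j_1<j_2<\cdots$ and a skipped
sequence $(u_k)$ with $\|x_{j_k}-u_k\|\le2^{-k}\eta$.

Let $u=\sum\alpha_ku_k$ be a finite sum. Since $\|u_k\|\ge1/2$,
Observation~\ref{O:ladder}(c) gives $|\alpha_k|\le8\|u\|$. By
Proposition~\ref{P:skipped},
\[
\Bigl\|\sum\theta_k\alpha_kx_{j_k}\Bigr\|\le(B+8\eta)\|u\|,
\qquad
\Bigl\|\sum\alpha_kx_{j_k}\Bigr\|\ge(1-8\eta)\|u\|.
\qedhere
\]
\end{proof}

An infinite-dimensional reflexive space contains a normalized weakly null
sequence. Thus we have the following.

\begin{corollary}\label{C:ubs}
Every infinite-dimensional UMD-space contains an unconditional basic
sequence. In particular, no hereditarily indecomposable space is a
UMD-space, and the uniformly convex space of \cite{Fe} has no
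infinite-dimensional UMD subspace.
\end{corollary}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Finite-dimensional decompositions and bases}\label{S:fdd}

We write FDD for ``finite-dimensional decomposition'', and we tacitly omit
summands equal to $\{0\}$. An FDD is {\em $1$-unconditional} if changing
the signs of the components preserves the norm.

We shall represent $X$ as a quotient of a space whose FDD consists of
overlapping finite-dimensional subspaces of $X$. Overlapping subspaces were
used in a similar way by Schlumprecht \cite{Sch}. Our norms are different:
they are inherited from $X\oplus\ell_q(X)$ or from $L_p(X)$, and this is
why local properties survive.

\begin{fact}[Pisier \cite{Pi1}]\label{F:Pisier}
On a superreflexive space there is an equivalent norm $|\cdot|$ such that,
for some $q\in[2,\infty)$ and $c>0$,
\[
\Bigl|\frac{a+b}2\Bigr|^q+c\,|a-b|^q\le\frac{|a|^q+|b|^q}2
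\qquad\text{for all $a,b$.}
\]
\end{fact}

Let $X$ be separable and superreflexive, and fix such a norm. Given a
ladder, write $d_n(x)=\inf\{|x-h|:h\in X_n\}$. We require the following for
all $n\ge1$.
\begin{enumerate}
\item[(L2)] {\em For each $x\in X$ there is $a\in E_{n+1}$ with
$x-a\in X_n$ and $|a|^q\le(1+2^{-n})\,d_n(x)^q$.}
\end{enumerate}
Once $X_n$ is chosen, this holds for every sufficiently large $E_{n+1}$.
Indeed, let $\lambda=(1+2^{-n})^{1/q}$. The unit ball of $(X/X_n,d_n)$ lies
in the convex hull of finitely many points of norm less than $\lambda$. It
suffices that $E_{n+1}$ contain, for each of these points, a lift of norm
less than $\lambda$.

\begin{lemma}\label{L:expand}
Suppose that the ladder satisfies {\rm(L2)}. There is a constant $C$ with
the following property. For each $x\in X$ there are $a_0=0,a_1,a_2,\dots$
such that $a_n\in E_{n+1}$, $x-a_n\in X_n$, $a_n\to x$, and the differences
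$y_n=a_n-a_{n-1}\in X_{n-1}\cap E_{n+1}$ satisfy
\[
\Bigl(\sum_{n\ge1}\|y_n\|^q\Bigr)^{1/q}\le C\|x\|.
\]
\end{lemma}

\begin{proof}
Take $a_n$ from (L2), and write $d_n=d_n(x)$. Then
$0=d_0\le d_1\le\dots\le|x|$. The midpoint of $a_{n-1}$ and $a_n$ lies in
$x+X_{n-1}$, so its norm is at least $d_{n-1}$. By Fact~\ref{F:Pisier},
\[
c\,|y_n|^q\le\tfrac12\bigl(|a_n|^q+|a_{n-1}|^q\bigr)-d_{n-1}^q
\le\tfrac12\bigl(d_n^q-d_{n-1}^q\bigr)+2^{1-n}|x|^q .
\]
Hence $c\sum|y_n|^q\le3|x|^q$. By Observation~\ref{O:ladder}(b), $a_n\to x$
weakly. Since $\limsup|a_n|\le|x|$ and $|\cdot|$ is uniformly convex,
$a_n\to x$ in norm.
\end{proof}

\begin{proposition}\label{P:super}
A separable superreflexive space $X$ is isomorphic to a quotient of a
subspace of $X\oplus\ell_q(X)$ which has an FDD.
\end{proposition}

\begin{proof}
Take a ladder satisfying (L2). Let $Z$ be the completion of the space of
finitely supported sequences $(y_n)_{n\ge1}$ with
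$y_n\in X_{n-1}\cap E_{n+1}$, under the norm
\[
\Bigl\|\sum y_n\Bigr\|+\Bigl(\sum\|y_n\|^q\Bigr)^{1/q}.
\]
Clearly $Z$ is a subspace of $X\oplus_1\ell_q(X)$. Since
$\sum_{n\le m}y_n\in E_{m+1}$ and $\sum_{n\ge m+2}y_n\in X_{m+1}$,
\eqref{E:ladder} gives
\[
\Bigl\|\sum_{n\le m}y_n\Bigr\|\le2\Bigl\|\sum_ny_n\Bigr\|+2\|y_{m+1}\|.
\]
So the truncation operators on $Z$ have norm at most $3$, and the
coordinate subspaces form an FDD. The map $(y_n)\mapsto\sum y_n$ extends to
a bounded operator from $Z$ to $X$. Given $x\in X$, the truncations of the
sequence $(y_n)$ from Lemma~\ref{L:expand} form a Cauchy sequence in $Z$,
and its limit is mapped to $x$.
\end{proof}

Suppose now that $X$ is separable and reflexive and has the approximation
property. We then require, in addition, the following for all $n\ge1$.
\begin{enumerate}
\item[(L3)] {\em There is a finite rank operator $R_n$ on $X$ such that
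$\|I-R_n\|\le9$, $R_n=I$ on $E_n$, $R_n=0$ on $X_n$,
$R_nX\subset E_{n+1}$ and $(I-R_n)X\subset X_{n-1}$.}
\end{enumerate}
To arrange this, recall Grothendieck's theorem that such a space and its
dual have the metric approximation property \cite[Section~1.e]{LT}. Let
$X_{n-1}$ and $E_n$ be given. By the usual perturbation there are finite
rank operators $R',R''$ on $X$, of norm at most $2$, such that $R'=I$ on
$E_n$ and $(R'')^*=I$ on $X_{n-1}^\perp$. Define $R_n$ by
$I-R_n=(I-R'')(I-R')$. Then take $X_n\subset\ker R_n$ and
$E_{n+1}\supset R_nX$.

In the next proof we cut an expansion at places where its terms are small.
This is the device of ``killing the overlap'' from \cite{Jo}.

\begin{proposition}\label{P:UMD}
Let $X$ be a separable UMD-space, $\beta=\beta_p(X)$ and $\eps>0$. There
are a subspace $Z$ of $L_p(X)$ with a $1$-unconditional FDD and an operator
$S\colon Z\to X$ with $\|S\|\le2(\beta+\eps)$ such that:
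\begin{enumerate}
\item[(a)] each $x\in X$ equals $Sz$ for some $z\in Z$ with
$\|z\|\le(\beta+\eps)\|x\|$;
\item[(b)] if $X$ has the approximation property, then there are finite
rank operators $T_k$ on $X$ such that $x=\sum T_kx$ and
$\|\sum\theta_kT_kx\|\le(\beta+\eps)\|x\|$ for all $x\in X$ and all signs
(the series converging in norm), and $Jx=\sum r_kT_kx$ defines an operator
$J\colon X\to Z$ with $SJ=I$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $B>\beta$ and $\eta>0$ with $B+(B+19)\eta\le\beta+\eps$. Take a
ladder satisfying (L1) and (L2), and also (L3) in case (b). Let $C$ be the
constant from Lemma~\ref{L:expand}. Put $N_{-1}=N_0=0$ and $I_0=\{0\}$.
Choose $N_1<N_2<\cdots$ so that, for $k\ge1$, the sets
$I_k=\{n:N_{k-1}<n<N_k\}$ are nonempty and
\begin{equation}\label{E:long}
C\,(\#I_k)^{-1/q}\le2^{-k}\eta .
\end{equation}
Let $G_k=X_{N_{k-2}}\cap E_{N_k}$, and let $Z$ be the closed span in
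$L_p(X)$ of the subspaces $r_kG_k$, $k\ge1$. These subspaces form a
$1$-unconditional FDD of $Z$.

Let $g_k\in G_k$, with only finitely many nonzero terms. For each value of
the random signs, $(r_kg_k)_{k\text{ odd}}$ is a skipped sequence. So
Proposition~\ref{P:skipped} and symmetry give
\[
\Bigl\|\sum_{k\text{ odd}}g_k\Bigr\|
\le B\Bigl\|\sum_{k\text{ odd}}r_kg_k\Bigr\|_p
\le B\Bigl\|\sum_kr_kg_k\Bigr\|_p .
\]
The same holds for even $k$. Thus $S(\sum r_kg_k)=\sum g_k$ defines an
operator with $\|S\|\le2B$.

\smallskip\noindent
(a) Fix $x\in X$, and let $a_n,y_n$ be as in Lemma~\ref{L:expand}. By
H\"older's inequality and \eqref{E:long},
\begin{equation}\label{E:small}
\frac1{\#I_k}\sum_{n\in I_k}\|y_n\|\le2^{-k}\eta\|x\|\qquad(k\ge1).
\end{equation}
Consider any choice of $n_k\in I_k$, $k\ge0$. For $k\ge1$ we have
$a_{n_k}-a_{n_{k-1}}\in G_k$, and
\[
a_{n_k}-a_{n_{k-1}}=u_k+y_{n_k},\qquad\text{where }\
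u_k=a_{n_k-1}-a_{n_{k-1}}\in X_{n_{k-1}}\cap E_{n_k}.
\]
The sequence $(u_k)$ is skipped, hence $B$-unconditional. Therefore, for
$1\le j\le l$ and all signs,
\begin{equation}\label{E:cut}
\Bigl\|\sum_{k=j}^l\theta_k(a_{n_k}-a_{n_{k-1}})\Bigr\|
\le B\|a_{n_l}-a_{n_{j-1}}\|+(B+1)\sum_{k=j}^l\|y_{n_k}\|.
\end{equation}
Let $\bar a_k$ be the average of $a_n$ over $n\in I_k$, and put
$z_k=\bar a_k-\bar a_{k-1}\in G_k$. Averaging \eqref{E:cut} over all
choices of $n_{j-1},\dots,n_l$ and using \eqref{E:small}, we get
\[
\Bigl\|\sum_{k=j}^l\theta_kz_k\Bigr\|
\le B\max_{m\in I_{j-1},\,n\in I_l}\|a_n-a_m\|+(B+1)2^{1-j}\eta\|x\|.
\]
Since $a_n\to x$, the series $\sum\theta_kz_k$ converges uniformly with
respect to the signs, and $\sum z_k=x$. Taking $j=1$ and $l\to\infty$, we
obtain
\begin{equation}\label{E:bound}
\Bigl\|\sum\theta_kz_k\Bigr\|\le\bigl(B+(B+1)\eta\bigr)\|x\|.
\end{equation}
So $z=\sum r_kz_k$ is as required.

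\smallskip\noindent
(b) For $k\ge1$ let $\bar R_k$ be the average of $R_n$ over $n\in I_k$. Put
$\bar R_0=0$ and $T_k=\bar R_k-\bar R_{k-1}$. The last two inclusions in
(L3) give $T_kX\subset G_k$. Write $x=a_{n-1}+y_n+(x-a_n)$. The first term
lies in $E_n$ and the last one in $X_n$, so $R_nx=a_{n-1}+R_ny_n$. Hence
\[
\|R_nx-a_n\|=\|(R_n-I)y_n\|\le9\|y_n\|.
\]
By \eqref{E:small}, $\|\bar R_kx-\bar a_k\|\le9\cdot2^{-k}\eta\|x\|$. It
follows that $\sum T_kx=x$ and $\sum\|T_kx-z_k\|\le18\eta\|x\|$. Thus
$\sum\theta_kT_kx$ converges uniformly with respect to the signs, and by
\eqref{E:bound} its norm is at most $(B+(B+19)\eta)\|x\|$. This proves (b).
\end{proof}

\begin{corollary}\label{C:dual}
Let $X$ be a separable UMD-space and $\eps>0$. Then $X$ embeds, with
distortion at most $2(\beta_p(X)+\eps)^2$, into a quotient $Y$ of $L_p(X)$
which has a $1$-unconditional FDD. In particular,
$\beta_p(Y)\le\beta_p(X)$.
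\end{corollary}

\begin{proof}
Apply Proposition~\ref{P:UMD} to $X^*$ and $p'$, and take $Y=Z^*$ with the
embedding $S^*$. Since $X$ is reflexive, $L_{p'}(X^*)$ is reflexive with
dual $L_p(X)$. So $Y$ is a quotient of $L_p(X)$, and the FDD of $Z$
dualizes to a $1$-unconditional FDD of $Y$.
\end{proof}

It remains to pass from FDDs to bases. Every space with an FDD is
complemented in a space with a basis \cite{Pe,JRZ}. The next lemma follows
Pe\l czy\'nski's idea of repeating each summand many times, with a norm
that preserves the properties we need.

\begin{lemma}\label{L:basis}
Every space $Z$ with an FDD is isometric to a $1$-complemented subspace of
a space $W$ with a basis, where $W$ is a quotient of a subspace of
$L_2(Z)\oplus_1\ell_2(L_{3/2}(\ell_2))$. If the FDD of $Z$ is
unconditional, then $W$ also has an unconditional FDD.
\end{lemma}

\begin{proof}
Let $(G_n)$ be the FDD, and let $K\ge1$ bound its partial sum projections.
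On $G_n$ choose a Euclidean norm $|\cdot|_n$, and then an integer $m_n$,
such that
\begin{equation}\label{E:mn}
2^n\|g\|\le|g|_n\le m_n^{1/6}\|g\|\qquad(g\in G_n).
\end{equation}
Let $\omega_n$ be independent random variables, uniformly distributed on
$\Omega_n=\{1,\dots,m_n\}$. Let $W_n$ be the space of all functions
$\Omega_n\to G_n$. For finitely supported sequences $f=(f_n)$ with
$f_n\in W_n$, put
\[
\|f\|_a=\Bigl(\E\Bigl\|\sum f_n(\omega_n)\Bigr\|^2\Bigr)^{1/2},\qquad
\|f\|_b=\Bigl(\sum\bigl(\E|f_n(\omega_n)|_n^{3/2}\bigr)^{4/3}\Bigr)^{1/2},
\]
and $\|f\|=\inf\{\|f'\|_a+\|f''\|_b:f=f'+f''\}$. This is a norm, since each
coordinate map is continuous for both $\|\cdot\|_a$ and $\|\cdot\|_b$. Let
$W$ be the completion. It is a quotient of the required kind.

The truncations $P_n$ to the first $n$ coordinates have norm at most $K$
for both $\|\cdot\|_a$ and $\|\cdot\|_b$, hence also on $W$. So $(W_n)$ is
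an FDD of $W$. In the same way, it is unconditional if $(G_n)$ is.

Let $(e_{n,i})_i$ be an orthonormal basis of $G_n$. Order the functions
$1_{\{s\}}e_{n,i}\in W_n$ lexicographically in $(n,s,i)$. Each partial sum
projection of this system has the form $P_{n-1}+M+D$. Here $Mf$ and $Df$
lie in $W_n$, and
\[
Mf=1_{\{1,\dots,s-1\}}f_n,\qquad Df=1_{\{s\}}\,\pi f_n(s),
\]
where $\pi$ is an orthogonal projection on $G_n$. The operator $M$ has norm
at most $2K$ for both $\|\cdot\|_a$ and $\|\cdot\|_b$. Further,
$\|Df\|_b\le\|f\|_b$, and \eqref{E:mn} gives
\[
\|Df\|_b\le m_n^{-2/3}|f_n(s)|_n\le m_n^{-1/2}\|f_n(s)\|\le2K\|f\|_a .
\]
So all partial sum projections have norm at most $5K$ on $W$, and the
system is a basis.

Finally, let $A\colon Z\to W$ send $\sum g_n$ to the sequence of constant
functions $(g_n)$, and let $Pf=\sum\E f_n(\omega_n)$. Then $\|A\|\le1$ and
$PA=I$. We have $\|Pf\|\le\|f\|_a$ by Jensen's inequality, and
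$\|Pf\|\le\|f\|_b$ by \eqref{E:mn}. Hence $P\colon W\to Z$ has norm at most
$1$.
\end{proof}

We also need two classical embedding results.

\begin{fact}\label{F:embed}
A space with an unconditional FDD embeds into a space with an unconditional
basis \cite[Theorem~1.g.5]{LT}. A reflexive subspace of a space with an
unconditional basis embeds into a reflexive space with an unconditional
basis \cite{FJT}.
\end{fact}

\begin{theorem}\label{T:main}
Let $X$ be a separable UMD-space.
\begin{enumerate}
\item[(a)] $X$ is isomorphic to a subspace of a UMD-space having both a
basis and an unconditional FDD, and to a quotient of such a space.
\item[(b)] $X$ is isomorphic to a complemented subspace of such a space if
and only if it has the approximation property.
\item[(c)] $X$ is isomorphic to a subspace of a reflexive space with an
unconditional basis, and to a quotient of such a space.
\end{enumerate}
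\end{theorem}

\begin{proof}
If $Z$ is a UMD-space, then so is the space $W$ of Lemma~\ref{L:basis}, by
Fact~\ref{F:UMD}(c). Hence (a) follows from Corollary~\ref{C:dual} and
Proposition~\ref{P:UMD}(a). Likewise, the ``if'' part of (b) follows from
Proposition~\ref{P:UMD}(b), since $JS$ is a projection onto $JX$. The
``only if'' part is clear. The first assertion of (c) follows from (a) and
Fact~\ref{F:embed}. For the second, apply the first to $X^*$ and take
adjoints.
\end{proof}

\begin{remark}
Parts (a) and (c) cannot be merged. For $1<p<\infty$, $p\ne2$, the Schatten
class $S_p$ is a UMD-space which embeds into no Banach lattice of finite
cotype \cite{Pi2}. So it embeds into no UMD-space with an unconditional
basis.
\end{remark}

\begin{theorem}\label{T:super}
Every separable superreflexive space is isomorphic to a subspace of a
superreflexive space with a basis, and to a quotient of such a space.
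\end{theorem}

\begin{proof}
Superreflexivity passes to subspaces, quotients, duals and finite direct
sums, and from $X$ to $L_s(\mu;X)$ for $1<s<\infty$. So the assertion about
quotients follows from Proposition~\ref{P:super} and Lemma~\ref{L:basis}.
For subspaces, apply it to $X^*$ and recall that the dual of a reflexive
space with a basis has a basis.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Further results and open problems}\label{S:further}

\subsection*{A converse to a theorem of Aldous}
Aldous \cite{Al} showed that $X$ is a UMD-space if $L_p(X)$ has an
unconditional basis. The literal converse fails, for instance for $X=S_p$
with $p\ne2$. With embeddings one gets a characterization.

\begin{theorem}
A separable Banach space $X$ is a UMD-space if and only if $L_p(X)$ embeds
into a space with an unconditional basis.
\end{theorem}

\begin{proof}
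For necessity, apply Theorem~\ref{T:main}(c) to $L_p(X)$. Sufficiency is
the classical gliding hump argument (compare \cite{Al}). Let
$df_k=r_kv_k(r_1,\dots,r_{k-1})$, $k\le N$. For any $n_1<\dots<n_N$, the
functions $r_{n_k}v_k(r_{n_1},\dots,r_{n_{k-1}})$ have the same joint
distribution as the $df_k$. When the earlier indices are fixed, the $k$-th
of them tends weakly to $0$ as $n_k\to\infty$. So their images can be made
arbitrarily close to successive blocks of the unconditional basis. Hence
Walsh-Paley martingale differences are unconditional in $L_p(X)$ with a
uniform constant. This is known to imply that $X$ is a UMD-space
\cite[Chapter~4]{HNVW}.
\end{proof}

\subsection*{Noncommutative $L_p$ spaces}
For every von Neumann algebra $\mathcal M$ and $1<p<\infty$, the space
$L_p(\mathcal M)$ is a UMD-space \cite[Section~7]{PX}. When $\mathcal M$ is
semifinite and hyperfinite with separable predual, noncommutative
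martingales provide an unconditional FDD (see \cite{PX}). By
Theorems~\ref{T:WU} and~\ref{T:main}, hyperfiniteness is not needed for
(WU) or (EU).

\begin{corollary}
Let $\mathcal M$ be a von Neumann algebra and $1<p<\infty$. Every
normalized weakly null sequence in $L_p(\mathcal M)$ has an unconditional
subsequence. Every separable subspace of $L_p(\mathcal M)$ embeds into a
reflexive space with an unconditional basis.
\end{corollary}

\subsection*{Operators on UMD-spaces}
Under the approximation property, the unconditional structure produces many
operators.

\begin{corollary}
Let $X$ be a separable infinite-dimensional UMD-space with the
approximation property. Then the Calkin algebra
$\mathcal L(X)/\mathcal K(X)$ is nonseparable. In particular, some operator
on $X$ is not a compact perturbation of a multiple of the identity.
\end{corollary}

\begin{proof}
In the proof of Proposition~\ref{P:UMD}, enlarge the spaces $E_{n+1}$
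during the construction so that $X_n\cap E_{n+1}\ne\{0\}$. Pick unit
vectors $v_k\in X_{N_{k-1}}\cap E_{N_{k-1}+1}$. They are weakly null by
Observation~\ref{O:ladder}(b). By (L3), $R_nv_k=0$ for $n\le N_{k-1}$ and
$R_nv_k=v_k$ for $n>N_{k-1}$. Hence, for each sequence of signs $\theta$,
the operator $T_\theta=\sum\theta_jT_j$ satisfies
$T_\theta v_k=\theta_kv_k$. If $\theta$ and $\theta'$ differ at infinitely
many places, then $T_\theta-T_{\theta'}$ has distance at least $2$ from the
compact operators. There are uncountably many sequences of signs which
pairwise differ in this way.
\end{proof}

The operators $T_k$ need not be projections, and our method leaves the
following questions unanswered.

\begin{problem}
Is every infinite-dimensional UMD-space a direct sum of two closed
infinite-dimensional subspaces?
\end{problem}

\begin{problem}
Does every UMD-space with a basis have an unconditional FDD?
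\end{problem}

\end{document}
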